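\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\G}{\mathrm{G}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}[pro]{Theorem}
\newtheorem{lema}[pro]{Lemma}
\newtheorem{coro}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[pro]{Remark}
\numberwithin{equation}{section}

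\title[Nearly $\G_2$ structures on Eschenburg spaces]{Infinitely many nearly $\G_2$ structures on every Eschenburg space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Eschenburg space $\SU(3)/\!/S^1$ carries infinitely many pairwise non-homothetic proper nearly $\G_2$ structures. In particular every Eschenburg space admits Einstein metrics. On the Aloff--Wallach space $N(1,1)$, whose squashed $3$-Sasaki structure is rigid, the moduli space of proper nearly $\G_2$ structures has infinitely many components. The structures are obtained by desingularising the sine cone over $(S^3\times S^3)/\Z_4$ while varying the circle in the biquotient. The obstruction is computed from the renormalised volumes of two asymptotically conical $\G_2$ spaces. A periodicity property of the Kreck--Stolz invariants shows that the construction reaches every Eschenburg space infinitely often.
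\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background from $\G_2$ geometry}
A positive $3$-form $\varphi$ on a closed $7$-manifold is a \emph{nearly $\G_2$ structure} if $d\varphi=\tau\star\varphi$ for a constant $\tau\neq0$. We always scale so that $\tau=\pm4$; the induced metric then has $\Ric=6g$. On a simply connected manifold there are two possibilities \cite{Bar,FKMS}. Either the metric is Sasaki--Einstein, or its cone has holonomy exactly $\mathrm{Spin}(7)$. In the second case $\varphi$ is called \emph{proper}.

K\"ahler geometry supplies Sasaki--Einstein metrics in abundance, including infinitely many families on $S^7$ \cite{BGK,LST}. Proper structures are much harder to find. The classical ones are the homogeneous structures on $S^7$, on the Berger space and on the Aloff--Wallach spaces $N(k,l)$, together with those obtained by squashing a $3$-Sasaki metric \cite{FKMS,GS}. A new inhomogeneous example on the Berger space was recently obtained by Salamon and Singhal \cite{SS}.

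The Aloff--Wallach spaces belong to the larger family of \emph{Eschenburg spaces} \cite{Es}. For $p,q\in\Z^3$ with $\sum p_i=\sum q_i$, let $S^1$ act on $\SU(3)$ by
\begin{equation}\label{action}
z\cdot g=\diag(z^{p_1},z^{p_2},z^{p_3})\,g\,\diag(z^{-q_1},z^{-q_2},z^{-q_3}).
\end{equation}
We write $X=(p;q)$ and call $X$ \emph{free} if this action is free. The quotient $E_X$ is then a closed simply connected $7$-manifold. We impose no curvature condition on $X$. To our knowledge, the Einstein metrics on these spaces recorded in the literature come from the homogeneous subfamily and from the $3$-Sasaki subfamily of \cite{BGM}.

\subsection{Background from deformation theory}
How many proper nearly $\G_2$ structures can one manifold carry? This question has mostly been studied locally. Alexandrov and Semmelmann \cite{AS} identified the infinitesimal deformations with an eigenspace of $\star d$. They found that it has dimension $8$ for the squashed structure on $N(1,1)$. These deformations are all obstructed, so that structure is rigid \cite{NS1,DS}. For a general squashed $3$-Sasaki structure, Nagy and Semmelmann \cite{NS2} expressed the infinitesimal deformations and their second order obstruction through eigenfunctions of the basic Laplacian.

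These results concern a neighbourhood of a known structure. We show that the moduli space can be infinite, and that this happens already on $N(1,1)$.

\subsection{Main results}

\begin{teo}\label{main1}
Every Eschenburg space carries a sequence of proper nearly $\G_2$ structures with $\Ric=6g$ whose volumes tend to zero. Each is invariant under a $3$-torus, and none is a squashed $3$-Sasaki structure.
\end{teo}

The volume is constant along smooth curves of Einstein metrics with $\Ric=6g$. Understanding components with respect to such curves, we obtain the following.

\begin{coro}
Every Eschenburg space admits Einstein metrics of positive scalar curvature, and is the link of infinitely many non-isometric cones with holonomy $\mathrm{Spin}(7)$. Its moduli space of proper nearly $\G_2$ structures has infinitely many components. This applies in particular to all Aloff--Wallach spaces.
\end{coro}

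Theorem \ref{main1} combines an analytic and a topological statement. Adding a constant to all six weights does not change \eqref{action}, so we normalise $q_3=0$. Then $X$ lies in a lattice $\Lambda\cong\Z^4$ and determines a point $[X]\in\R P^3$. Both statements concern
\[
X_0=(1,1,4;\,3,3,0).
\]
This circle acts with finite stabilisers. Its quotient is an orbifold with $b_3=1$, whereas every Eschenburg space has $b_3=0$.

\begin{teo}\label{main2}
There are a neighbourhood $\mathcal U$ of $[X_0]$ in $\R P^3$ and a constant $C$ with the following property. If $X$ is free and $[X]\in\mathcal U$, then $E_X$ carries a nearly $\G_2$ structure with $\Ric=6g$ such that
\begin{itemize}
\item[(i)] it is invariant under a $3$-torus;
\item[(ii)] its metric has no Killing field of constant non-zero length;
\item[(iii)] its volume is at most $C/|X|$.
\end{itemize}
\end{teo}

Sasaki metrics and squashed $3$-Sasaki metrics have unit Killing fields. Hence (ii) implies that the structure is proper and does not arise by squashing.

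\begin{teo}\label{main3}
Let $E$ be an Eschenburg space and let $\mathcal U$ be a neighbourhood of $[X_0]$. There are infinitely many free $X\in\Lambda$ with $[X]\in\mathcal U$ such that $E_X$ is diffeomorphic to $E$.
\end{teo}

\begin{rema}
Desingularising a sine cone is the idea behind the nearly K\"ahler structures of Foscolo and Haskins \cite{FH}. In the nearly $\G_2$ setting, obstructions were found by Schiemanowski \cite{Sch}, and a sine cone desingularisation is studied in \cite{SS}. For the torsion-free analogue see \cite{Ka}. We use different fillings at the two tips, one due to Bryant and Salamon \cite{BS} and one due to Foscolo, Haskins and Nordstr\"om \cite{FHN}. Their leading obstructions cancel. The next obstruction does not vanish, and we balance it against the change of circle. Varying a circle quotient to obtain infinitely many Einstein metrics on one manifold goes back to Wang and Ziller \cite{WZ}.
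\end{rema}

\begin{rema}
We do not obtain a continuous family of proper nearly $\G_2$ structures, and we do not decide whether the new structures are rigid.
\end{rema}

\subsection{Outline of the paper}
Section \ref{prelim} describes the orbifold defined by $X_0$. On invariant forms, passing to a nearby circle amounts to a small zeroth order perturbation of $d$. Section \ref{sine} treats the linearised equation on the sine cone. Section \ref{AC} describes the two fillings and compares their renormalised volumes. In section \ref{glue} we solve a gauge-fixed equation up to a $2$-dimensional obstruction. In section \ref{obs} we compute this obstruction and prove Theorem \ref{main2}. Section \ref{top}, which is independent of the analysis, proves Theorem \ref{main3} and then deduces Theorem \ref{main1}.

\section{Preliminaries}\label{prelim}

\subsection{Elements of $\G_2$ geometry}
We follow the conventions of \cite{Br}. A positive $3$-form $\varphi$ determines a metric, an orientation and the $4$-form $\psi=\Theta(\varphi)=\star\varphi$. The form $-\varphi$ determines the same metric and $4$-form, and the opposite orientation. The sign of $\tau$ is therefore immaterial. With $\pi_k$ the projections onto $\G_2$ types,
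\begin{equation}\label{lin}
\Theta(\varphi+\chi)=\psi+\star\left(\tfrac43\pi_1+\pi_7-\pi_{27}\right)\chi+O(|\chi|^2).
\end{equation}
The elements of $\Lambda^4_1\oplus\Lambda^4_7$ are the forms $f\psi+\alpha\wedge\varphi$. If $\pi_7d\varphi=3\theta\wedge\varphi$, then $\pi_7d\psi=4\theta\wedge\psi$. For a $2$-form $\beta$ and a $1$-form $\theta$,
\begin{equation}\label{alg}
\beta\wedge\varphi=\star(2\pi_7\beta-\pi_{14}\beta),\qquad \pi_{14}\beta\wedge\psi=0,\qquad \star(\theta\wedge\psi)\wedge\psi=3\star\theta .
\end{equation}

\subsection{Eschenburg spaces}\label{esch}
The circles \eqref{action} lie in a $4$-torus $T$ acting on $\SU(3)$. On $\Lambda$ consider the quadratic form of signature $(2,2)$
\[
Q(X)=p_1p_2+p_2p_3+p_3p_1-q_1q_2=\tfrac12\left(|q|^2-|p|^2\right).
\]
An element of prime order $\ell$ has a fixed point exactly when $p$ and $q$ agree modulo $\ell$ up to order. Since $\prod(x-p_i)-\prod(x-q_i)=Q(X)x-p_1p_2p_3$, we get
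\begin{equation}\label{free}
X\ \text{is free}\iff \gcd(Q(X),p_1p_2p_3)=1 .
\end{equation}
In that case $Q(X)\ne0$ and $E_X$ is spin, with $H^2=\Z$ and $H^3=0$. The group $H^4$ is cyclic of order $|Q(X)|$, generated by the square of a generator of $H^2$. See \cite{Es,Kr,CEZ}.

We have $Q(X_0)=0$. The circle of $X_0$ consists of the maps $g\mapsto D(z)gD(z)$, where $D(z)=\diag(z,z,z^{-2})$. Let $Y$ be the quotient orbifold. The group $G=\SU(2)\times\SU(2)$ of upper left blocks acts on $Y$ by $(A_1,A_2)[g]=[A_1gA_2^{-1}]$, and the orbits are the level sets of $|g_{33}|$. Let $o(\vartheta)$, for $0\le\vartheta\le\pi/2$, be the rotation through $\vartheta$ in the last two coordinates. Write $z$ also for $\diag(z,\bar z)\in\SU(2)$. Solving $A_1\,o\,A_2^{-1}=D(z)\,o\,D(z)$ gives the stabilisers
\[
H=\{(z,\bar z):z^4=1\},\qquad K_1=\{(z,\bar z):|z|=1\},\qquad K_2=\{(A_1,\pm A_1)\}
\]
for $0<\vartheta<\pi/2$, for $\vartheta=\pi/2$ and for $\vartheta=0$, respectively. The principal orbit is thus $N=G/H=(S^3\times S^3)/\Z_4$. Tubular neighbourhoods of the two singular orbits are
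\[
W_1=G\times_{K_1}\R^2,\qquad W_2=\left(G\times_{\Delta\SU(2)}\R^4\right)/H .
\]
Here $K_1$ acts on $\R^2$ with weight $4$, and the action of $H$ extends right translation on the principal orbits.

Left multiplication by $D(z^2)$ sends $[o]$ to $[D(z)oD(z)^{-1}]=(z^{-3},z^{-3})[o]$. So $T$ acts on $Y$ through the maximal torus of $G$ and right translations by the diagonal circle. Complex conjugation $\sigma$ of $\SU(3)$ inverts $T$, and acts on $N$ as conjugation by the pair of unit quaternions $(j,j)$.

From now on \emph{invariant} means invariant under $T$ and $\sigma$. Let $\SU(2)^3$ act on $S^3\times S^3$ by left translations and diagonal right translations. An invariant tensor on $N$ lifts to a tensor fixed by the maximal torus of $\SU(2)^3$ and by $(j,j,j)$. The purpose of $\sigma$ is that \emph{the adjoint representation of $\SU(2)^3$ has no non-zero invariant vector}.

\subsection{Changing the circle}\label{twist}
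The following is a case of Swann's twist construction \cite{Sw}. Fix a closed tubular neighbourhood $C_1\subset Y$ of $\{g_{33}=0\}$. Choose a $T$-invariant $1$-form $A$ on $\SU(3)$ with $A(X_0)=1$ and $\sigma^*A=-A$, such that $A=\frac14d\arg g_{33}$ outside a compact subset of the interior of $C_1$. If $[X]$ is close to $[X_0]$, write
\[
X=\tfrac{p_3}{4}(X_0+v).
\]
Then $v$ is small and preserves $g_{33}$. So $A(v)$ and $dA$ descend to $Y$ and are supported in the interior of $C_1$.

Suppose that $X$ is free. The distribution $\ker A$ is transverse to both circles, so it identifies invariant tensors on $Y$ with invariant tensors on $E_X$. This respects all algebraic operations. A form $\beta$ on $Y$ corresponds to the $X$-basic form $\beta-(1+A(v))^{-1}A\wedge(v\lrcorner\beta)$. Differentiating and restricting to $\ker A$, we see that the exterior derivative of $E_X$ becomes
\begin{equation}\label{dv}
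d_v\beta=d\beta-(1+A(v))^{-1}\,dA\wedge(v\lrcorner\beta).
\end{equation}
Integrating $A\wedge\beta$ along the two circles gives, for an invariant $7$-form,
\begin{equation}\label{int}
\int_{E_X}\beta=\frac4{|p_3|}\int_Y(1+A(v))^{-1}\beta .
\end{equation}
Outside $C_1$ the distribution $\ker A$ is integrable. There corresponding invariant metrics on $E_X$ and on the smooth part of $Y$ are locally isometric.

\section{Spectral theory for $\star d$ on the sine cone}\label{sine}

\subsection{The link}
Let $e_i,f_i$ be left invariant coframes on the two factors of $G$, with $de_1=-e_2\wedge e_3$ and cyclically, and likewise for $f_i$. We take $e_3,f_3$ dual to the diagonal tori. The homogeneous nearly K\"ahler structure $(\omega,\Omega)$ descends to $N$. The form $\omega$ is a positive multiple of $\sum e_i\wedge f_i$, and
\[
d\omega=3\re\Omega,\qquad d\im\Omega=-2\omega^2 .
\]
The cone over $N$ carries the torsion-free structure
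\[
\varphi_C=r^2dr\wedge\omega+r^3\re\Omega,\qquad \psi_C=\tfrac12r^4\omega^2-r^3dr\wedge\im\Omega ,
\]
whose restricted holonomy is $\G_2$.

Write $*$ for the Hodge star of $N$, and $\cH$ for the $2$-dimensional space of harmonic $3$-forms on $N$. On $\cH$ we have $*^2=-1$. Elements of $\cH$ lift to $\SU(2)^3$-invariant forms. Their products with $\omega$ vanish, since there is no non-zero $\SU(2)^3$-invariant $5$-form. Their products with $\Omega$ vanish too, being constant with integral zero. So they are of type $27$ on the cone, and also on the sine cone below.

\begin{lema}\label{link}
Let $\alpha$ be an invariant coclosed $2$-form on $N$ with $\Delta\alpha=\ell(\ell-1)\alpha$, where $\ell\in\{2,3,4\}$. Then $\alpha$ is a constant multiple of $\omega$, and $\alpha=0$ unless $\ell=4$.
\end{lema}

\begin{proof}
We use the following fact from \cite{MS}. On functions and on coclosed primitive $(1,1)$-forms of $S^3\times S^3$, the Laplacian equals the Casimir operator of $\SU(2)^3$. Its value on the representation of highest weight $(k_1,k_2,k_3)$ is $\frac32\sum k_i(k_i+2)$. The values $2$, $6$ and $14$ do not occur, and $12$ occurs only for the summands of the adjoint representation.

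The form $B=r^{\ell-1}\alpha$ on the cone satisfies $d^*B=0$ and $d^*dB=0$. Hence $\pi_7B=V\lrcorner\varphi_C$ for a harmonic vector field $V$ which is homogeneous of order $\nu=\ell-3$. As the cone is Ricci-flat, integrating $\langle\nabla^*\nabla V,V\rangle=0$ over $N$ gives $\nu(\nu+5)\|V\|^2=\|\nabla_{TN}V\|^2$. There are no parallel vector fields, so $V=0$ if $\nu=-1$ or $\nu=0$.

If $\nu=1$, then $V$ is the sum of a multiple of $r\partial_r$, a Killing field of $N$ and a gradient $\nabla(r^2u)$ with $\Delta u=14u$; see \cite[\S7]{CT}. There is no such $u\ne0$. The Killing fields of $S^3\times S^3$ form the adjoint representation, so none is invariant. Thus $V$ is a multiple of $r\partial_r$. Now $r\partial_r\lrcorner\varphi_C=r^3\omega$ and $\Delta\omega=12\omega$.

In all cases we may therefore assume $\pi_7B=0$, after subtracting a multiple of $\omega$ if $\ell=4$. This says that $\alpha$ is primitive of type $(1,1)$. By the first paragraph and invariance, $\alpha=0$.
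\end{proof}

\subsection{Eigenforms on the sine cone}
Fix $\tau\in\{4,-4\}$ and put $S=\sin s$. On $(0,\pi)\times N$ the form
\begin{equation}\label{phiS}
\varphi_S=S^2ds\wedge\omega+S^3\cos s\,\re\Omega-\tfrac\tau4S^4\im\Omega
\end{equation}
induces the metric $ds^2+S^2g_N$ and satisfies $d\varphi_S=\tau\psi_S$ \cite{BM}. It is asymptotic to $\varphi_C$ at $s=0$, with $r=s$. It is asymptotic to $-\varphi_C$ at $s=\pi$, with $r=\pi-s$.

The norm of the Weyl tensor is a non-zero multiple of $S^{-2}$. Hence every Killing field preserves $s$ and comes from $N$. In particular the sine cone has no non-zero invariant Killing field.

We need two kinds of solutions of $(d+\tau\star_S)\chi=0$. The first is the form $\chi_0$ obtained from \eqref{phiS} by changing the sign of $\tau$. It satisfies $\langle\chi_0,\varphi_S\rangle=8\cos^2s-1$. The second is
\[
\zeta_\lambda=\cos(\tau s)\,\lambda+\sin(\tau s)*\!\lambda,\qquad\lambda\in\cH .
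\]
Its norm is a multiple of $S^{-3}$. As a form on $N$, it equals $\lambda$ at both $s=0$ and $s=\pi$.

Fix a smooth function $h(s)\ge0$ with support in $|s-\frac\pi2|<\frac14$ and $\int h\,ds=1$. Define closed $4$-forms $K(\lambda)=h\,ds\wedge\zeta_\lambda$. Then
\begin{equation}\label{pair}
\int K(\lambda)\wedge\zeta_\mu=\int_N\lambda\wedge\mu\qquad(\lambda,\mu\in\cH).
\end{equation}

\begin{pro}\label{sinekernel}
Let $\chi$ be an invariant $3$-form on the sine cone with $|\chi|\le CS^{-\kappa}$ for some $\kappa<3$. Suppose that
\[
(d+\tau\star_S)\chi+\tau\lambda_0h\psi_S-K(\lambda)=0
\]
with $\lambda_0\in\R$ and $\lambda\in\cH$. Then $\lambda_0=0$, $\lambda=0$ and $\chi\in\R\chi_0$.
\end{pro}

\begin{proof}
Write $\chi=ds\wedge\alpha(s)+\beta(s)$. The growth bound gives $\beta(s)\to0$ uniformly on $N$ at both ends. So we may wedge the equation with $\zeta_\mu$ or $\chi_0$ and integrate by parts without boundary terms. We have $\psi_S\wedge\zeta_\mu=0$ and $K(\lambda)\wedge\chi_0=0$, and $8\cos^2s-1<0$ on the support of $h$. With \eqref{pair} this gives $\lambda=0$ and $\lambda_0=0$.

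The equation now reads
\[
d_N\beta+\tau S^2*\!\alpha=0,\qquad \beta'=d_N\alpha+\tau*\!\beta .
\]
The harmonic part of $\beta$ has constant norm on $N$, so it vanishes. Expand the rest in terms $x(s)\,d\alpha_j+y(s)*\!d\alpha_j$, where the $\alpha_j$ are invariant coexact $2$-forms with $\Delta\alpha_j=\ell(\ell-1)\alpha_j$ and $\ell>1$. For each term we obtain
\[
y'=\tau x,\qquad -y''+\frac{\ell(\ell-1)}{\sin^2s}\,y=16y,\qquad y(0)=y(\pi)=0 .
\]
This P\"oschl--Teller operator has the simple eigenvalues $(\ell+n)^2$, $n=0,1,2,\dots$. Hence $y=0$ unless $\ell\in\{2,3,4\}$. By Lemma \ref{link} the space of solutions has dimension at most one, and it contains $\chi_0$.
\end{proof}

\section{The asymptotically conical pieces}\label{AC}

\subsection{The two fillings}
For $c=\pm1$ and a function $b=b(a)$ consider the closed invariant form
\begin{equation}\label{ansatz}
\varphi=c\,(f_{123}-e_{123})+d\big(a\,(e_1\wedge f_1+e_2\wedge f_2)+b\,e_3\wedge f_3\big).
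\end{equation}
Put
\[
F=(b+c)^2\left(4a^2-(b-c)^2\right),\qquad L=(Fb')^{1/3}.
\]
By \cite[\S3]{FHN}, the volume form of a $\G_2$ structure \eqref{ansatz} is a universal constant times $L\,da\wedge e_{123}\wedge f_{123}$. The structure is torsion-free when $b$ solves the Euler--Lagrange equation of $L$, namely
\begin{equation}\label{EL}
2Fb''=b'(F_a-2b'F_b).
\end{equation}

\begin{teo}[\cite{FHN,BS}]\label{fillings}
\begin{itemize}
\item[(i)] For $c=1$ there is a solution of \eqref{EL} on $0<a<\infty$ with $F>0$, $b'>0$ and $b(0)=1$, such that $b/a\to1$ and $b'\to1$ at infinity. It extends to a complete asymptotically conical torsion-free structure $\varphi_1$ on $W_1$.
\item[(ii)] For $c=-1$ the solution $b=a$, $a>1$, extends to a complete asymptotically conical structure with holonomy $\G_2$ on $G\times_{\Delta\SU(2)}\R^4$. It descends to a structure $\varphi_2$ on the orbifold $W_2$.
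\end{itemize}
\end{teo}

Part (i) is the case $m=n=1$ of the asymptotically conical metrics on the spaces $M_{m,n}$ in \cite[\S7]{FHN}. Part (ii) is the Bryant--Salamon metric. We write $c_1=1$ and $c_2=-1$, and $g_i,\psi_i$ for the metric and $4$-form of $\varphi_i$.

The first solution is not explicit, and we need some inequalities for it. Set
\[
u=b-a,\quad w=b',\quad x=2a-b+1,\quad y=b+1,\quad z=2a+b-1 .
\]
Then $F=xy^2z$ and $y-x=2u$, and $x,y,z$ are positive. Equation \eqref{EL} becomes
\begin{equation}\label{ODE}
\frac{w'}w=\frac{1+w}x+\frac{1-w}z-\frac{2w}y .
\end{equation}

\begin{lema}\label{ode}
As $a\to\infty$ we have $u^{(k)}=O(a^{-2.1-k})$ for every $k\ge0$. For all $a>0$,
\[
u>0,\qquad w<x/y<1,\qquad u\,(z+4)^2<16 .
\]
\end{lema}

\begin{proof}
Since $u=0$ solves \eqref{ODE}, the pair $(u/a,u')$ satisfies a homogeneous linear system in the variable $\log a$. This pair tends to zero, and the coefficients converge to those of
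\[
a^2u''+\tfrac43au'-4u=0 .
\]
The exponents of this equation are $(-1\pm\sqrt{145})/6$. One is greater than $1$ and the other is less than $-2.1$. Exponential dichotomy gives the decay of $u$ and $u'$, and the equation gives that of the higher derivatives.

At a critical point of $u$, equation \eqref{ODE} gives $u''=4u/(xy)$. So $u$ has no negative minimum and no positive interior maximum. It has no double zero, by uniqueness. As $u(0)=1$ and $u\to0$, we get $u>0$ and $u'<0$. This means $x<y$ and $w<1$. Now \eqref{ODE} shows that $w'>0$, whence $b-1<aw$.

Let $m=wy-x$. At a zero of $m$, equation \eqref{ODE} gives
\[
m'=(1-w)\left(\frac xz-1+w\right)=\frac{1-w}z\,\big(wz-2(b-1)\big)>0,
\]
because $z>2a$. So if $m\ge0$ at some point, then $m>0$ from there on. On the other hand,
\[
\big(u(z+4)^2\big)'=3(z+4)\,m ,
\]
and $u(z+4)^2$ is positive and tends to zero. Therefore $m<0$ everywhere, and $u(z+4)^2$ decreases from its initial value $16$.
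\end{proof}

Let $\gamma\in\cH$ be the harmonic part of $f_{123}-e_{123}$. It is non-zero, and by $\SU(2)^3$-invariance it differs from $f_{123}-e_{123}$ by a multiple of $d\omega$. Define a coordinate $r$ on the end of $W_i$ by making $a$ a suitable affine function of $r^3$. By Lemma \ref{ode},
\begin{equation}\label{asym}
\varphi_i=\varphi_C+c_i\gamma+d\xi_i,\qquad |\nabla^k\xi_1|=O(r^{-8-k}),\qquad\xi_2=0 .
\end{equation}
The form $\gamma$ has type $27$ and its norm is a multiple of $r^{-3}$. So \eqref{lin} gives
\begin{equation}\label{asympsi}
\psi_i=\psi_C-c_i\star_C\gamma+\psi^{(6)}+O(r^{-9}),
\end{equation}
where $\psi^{(6)}$ is homogeneous of order $-6$.

We also need a result of Hodge theory \cite[\S4]{KL}. Let $W$ be an asymptotically conical $\G_2$ manifold, and let $\kappa<3$ be close enough to $3$. Then the closed and coclosed $3$-forms of size $O(r^{-\kappa})$ form a space of dimension $\dim H^3_c(W)$ plus the rank of the restriction map from $H^3(W)$ to the link.

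The space $W_1$ retracts onto $S^2\times S^3$, and the smooth cover of $W_2$ retracts onto $S^3$. In both cases $H^3_c=0$ and the rank is one. We fix from now on $\kappa\in(2,3)$ such that
\begin{itemize}
\item[(K1)] on each $W_i$, all closed and coclosed $3$-forms of size $O(r^{-\kappa})$ are multiples of one form $k_i$;
\item[(K2)] $-\kappa$ is not an indicial root of $d+d^*$ on the cone.
\end{itemize}
By (K2), a closed and coclosed form on the whole cone which is bounded by $Cr^{-\kappa}$ vanishes.

\subsection{The renormalised volumes}
By \eqref{asym},
\[
\Vol\big(W_i\setminus\{r>R\}\big)=A_7R^7+A_4R^4+A_1R+\cV_i+o(1)
\]
for certain constants. We call $\cV_i$ the renormalised volume, by analogy with the ALE case \cite{BH}.

\begin{pro}\label{volumes}
We have $\cV_2>0$ and $\cV_1\ge-\frac23\cV_2$.
\end{pro}

\begin{proof}
Call the constant term of an expansion in $a^{7/3},a^{4/3},a^{1/3},1$ at infinity its finite part. Up to a common positive factor, which we drop, $\cV_i$ is the finite part of $\int L\,da$.

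The function $F$ is homogeneous of degree $4$ in $(a,b-c,c)$. Together with \eqref{EL} this gives
\[
\frac d{da}\left[L\Big(2a+\frac{b-c}{b'}\Big)\right]=7L-\frac{4cL}{b+c}.
\]
The bracket vanishes at the singular orbit; for $c=1$ use $b-1<aw$. Its finite part is zero, by the decay of $u$. Hence $\cV_i$ is the finite part of $\frac{4c}7\int L/(b+c)\,da$.

For $c=-1$ the integrand is $(3a+1)^{1/3}$ on $a>1$. Thus $\cV_2=\frac47\,4^{1/3}$.

For $c=1$ the integrand is $z^{1/3}(wx/y)^{1/3}$. The function $z^{4/3}/4$ vanishes at $a=0$, has finite part zero and has derivative $z^{1/3}(2+w)/3$. Therefore
\[
\cV_1=-\frac47\int_0^\infty z^{1/3}\left[\frac{2+w}3-\Big(\frac{wx}y\Big)^{1/3}\right]da .
\]
By Lemma \ref{ode} we have $(wx/y)^{1/3}\ge w^{2/3}\ge w$. So the bracket is at most $\frac23(1-w)=-\frac23u'$. The same lemma gives $z<4u^{-1/2}-4$. By Jensen's inequality,
\[
\cV_1\ge-\frac47\cdot\frac23\int_0^1(4u^{-1/2}-4)^{1/3}du\ge-\frac47\cdot\frac23\,4^{1/3}.\qedhere
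\]
\end{proof}

\section{The gluing construction}\label{glue}

\subsection{The approximate solution}
The parameters are a free $X$ with $v$ small, the sign of $\tau$, and two small scales
\[
t=t_1>0,\qquad 0.95\le t_2/t_1\le1.05 .
\]
Put $\eps=t+|v|$. Constants are independent of all parameters unless we say otherwise.

Fix a large $R$ and let $C_i=W_i\setminus\{r>2R\}$ be the \emph{cores}. We may assume that $k_i$ does not vanish identically on $C_i$ unless $k_i=0$. Join the cores by the \emph{neck} $[2Rt_1,\pi-2Rt_2]\times N$, setting $s=t_1r$ at one end and $\pi-s=t_2r$ at the other. By section \ref{esch} the result is equivariantly diffeomorphic to $Y$. We choose the identifications to depend smoothly on $(t_1,t_2)$ and to be constant on the cores. We use this $C_1$ in section \ref{twist}.

Let $\beta(r)$ be a cut-off function, equal to $0$ for $r\le R$ and to $1$ for $r\ge\frac32R$. Let $\beta_0(s)$ equal $1$ for $s\le\pi/4$ and $0$ for $s\ge\pi/3$. Put $\zeta=\zeta_\gamma$ and $m(s)=t_1^3+(t_2^3-t_1^3)\int_0^sh$. Define
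\[
\varphi_0=\begin{cases}
c_it_i^3\varphi_i+\beta\,\big(\varphi_S-c_it_i^3\varphi_C+t_i^3(\zeta-\gamma)\big)&\text{on }C_i,\\[2pt]
\varphi_S+m\,\zeta+t_1^3\,d(\beta_0\xi_1)&\text{on the neck.}
\end{cases}
\]
The definitions match by \eqref{asym}. This is where we use that the two fillings have opposite classes $c_i\gamma$. For small $t$ the form $\varphi_0$ is positive and invariant. Write $g_0,\psi_0,\star_0$ for its associated objects.

Let $\rho$ be a smooth function comparable to $t$ on the cores and to $\sin s$ on the neck. In the next lemma and its proof, a bound $O(f)$ includes the same bound for $\rho^k\nabla^k$, for each $k$.

\begin{lema}\label{error}
The forms $e_0=d\varphi_0-\tau\psi_0-(t_2^3-t_1^3)K(\gamma)$ and $d\psi_0$ are both $O((t/\rho)^6)$.
\end{lema}

\begin{proof}
On $C_i$ the form $\varphi_0$ differs by $O(t)$ from the torsion-free form $c_it_i^3\varphi_i$. So both expressions are $O(1)$ there.

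On the neck write $\psi_0=\psi_S-m\star_S\zeta+\cR$. Since $\zeta$ has type $27$, equation \eqref{lin} gives $\cR=O((t/\rho)^6)$. We have $e_0=-\tau\cR$ and $d\psi_0=d\cR$. This proves the first claim, and the second for $\pi/4\le s\le3\pi/4$.

Near the $i$-th tip compare $\cR$ with the closed form $\cR_C=t_i^4(\psi_i-\psi_C+c_i\star_C\gamma)$. It is the same Taylor remainder as $\cR$, with $(\varphi_S,\zeta)$ replaced by $(c_it_i^3\varphi_C,\gamma)$. This replacement is a relative change of size $O(\rho)$. Hence $\cR-\cR_C=O(\rho(t/\rho)^6)$, and $d\cR=O((t/\rho)^6)$.
\end{proof}

\subsection{The linear estimate}
For a tensor $\chi$ on $Y$ let $\|\chi\|_k$ be the supremum over all points of $(\rho/t)^\kappa$ times the scale-invariant $C^{k,1/2}$ norm of $\chi$ on a ball of radius comparable to $\rho$. We use the Banach spaces
\begin{align*}
\mathcal X&=\{(\chi,\lambda_0,\mu)\},& &\text{with norm }\ \|\chi\|_1+t^{-\kappa}(|\lambda_0|+|\mu|),\\
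\mathcal Y&=\{e\},& &\text{with norm }\ \|\rho\,e\|_0+\|\rho\,d_ve\|_0 .
\end{align*}
Here $\chi$ is an invariant $3$-form, $\lambda_0\in\R$, $\mu\in\cH$, and $e$ is an invariant $4$-form. Note that $e$ and $d_ve$ carry the same weight. Define
\[
P(\chi,\lambda_0,\mu)=(d_v+\tau\star_0)\chi+\tau\lambda_0h\psi_0-K(\mu),
\]
and define $l=(l_0,l_1,l_2)$ by
\[
l_0(\chi)=t^{-\kappa}\int h\,\chi\wedge\star_S\chi_0,\qquad l_i(\chi)=t_i^{-3}\langle\chi,k_i\rangle_{L^2(C_i,g_i)}\quad(i=1,2).
\]

\begin{pro}\label{linear}
For small $\eps$ the map $(P,l):\mathcal X\to\mathcal Y\oplus\R^3$ is an isomorphism with uniformly bounded inverse.
\end{pro}

\begin{proof}
We first check that the index is zero, working on the closed manifold $E_X$. The operator $\star_0d$ on $3$-forms is self-adjoint. It vanishes on closed forms and has discrete spectrum on coexact forms. So $d+\tau\star_0$ has a finite-dimensional kernel, and $(d+\tau\star_0)\chi=e$ is solvable in $L^2$ exactly when $\star_0e$ is orthogonal to that kernel. A solution also satisfies $\tau\,d\star_0\chi=de$. If $e\in\mathcal Y$, elliptic regularity for $d+d^*$ then gives $\chi\in C^{1,1/2}$. All this holds for invariant forms. Adding three unknowns and three equations keeps the index zero.

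It remains to prove a uniform estimate. Suppose that it fails. Then there is a sequence with $\eps\to0$ and elements of norm $1$ in $\mathcal X$ whose images tend to zero. The norm of $\mathcal Y$ controls both $d_v\chi+\tau\star_0\chi$ and $d_v\star_0\chi$, up to the terms in $\lambda_0$ and $\mu$. By \eqref{dv}, $\rho(d_v-d)$ is an operator of order zero and size $O(|v|)$. So we have uniform interior Schauder estimates at the scale $\rho$.

A subsequence of $t^{-\kappa}(\chi,\lambda_0,\mu)$ converges locally on the sine cone to a solution as in Proposition \ref{sinekernel}. Since $l_0(\chi)\to0$, this limit is zero. By the Schauder estimates there are therefore points at which $(\rho/t)^\kappa|\chi|$ is bounded below, and $\rho\to0$ at these points.

Rescale about these points. The term $\tau\star_0\chi$ disappears in the limit, and we obtain a non-zero closed and coclosed $3$-form bounded by $Cr^{-\kappa}$. If $\rho/t$ stays bounded, this form lives on some $W_i$ and is orthogonal to $k_i$ over $C_i$. That contradicts (K1). If $\rho/t\to\infty$, it lives on the cone, which contradicts (K2).
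\end{proof}

\subsection{The nonlinear equation}
We fix the gauge by a variant of a device of Joyce \cite[\S10.3]{J}. For a $3$-form $\chi$ define a function $f$ and a $1$-form $\alpha$ by
\[
f\psi_0+\alpha\wedge\varphi_0=\star_0\left(\tfrac73\pi_1+2\pi_7\right)\chi .
\]
Put $\varphi=\varphi_0+\chi$ and
\[
\Psi=(1-f-\lambda_0h)\,\Theta(\varphi)-\alpha\wedge\varphi .
\]
By \eqref{lin}, $\Psi=\psi_0-\star_0\chi-\lambda_0h\psi_0+\cN$, where $\cN$ is a smooth pointwise function of $(\chi,\lambda_0h)$ vanishing to second order.

\begin{pro}\label{nonlinear}
For small $\eps$ there is $(\chi,\lambda_0,\mu)\in\mathcal X$, of norm $O(\eps)$ and depending continuously on $(t_1,t_2)$, such that $\varphi$ is smooth and
\begin{equation}\label{eq}
d_v\varphi=\tau\Psi+K(\lambda),\qquad\lambda=(t_2^3-t_1^3)\gamma+\mu .
\end{equation}
\end{pro}

\begin{proof}
Equation \eqref{eq} is equivalent to
\begin{equation}\label{fixed}
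P(\chi,\lambda_0,\mu)=-e_v+\tau\cN,\qquad e_v=e_0+(d_v-d)\varphi_0 .
\end{equation}
Since $d_v^2=0$, we have $d_ve_v=-\tau d_v\psi_0$. Lemma \ref{error} and \eqref{dv} now give $\|e_v\|_{\mathcal Y}=O(\eps)$. The weight $(t/\rho)^\kappa$ is bounded, so for small $\mathbf u,\mathbf u'\in\mathcal X$,
\[
\|\cN(\mathbf u)-\cN(\mathbf u')\|_{\mathcal Y}\le C(\|\mathbf u\|+\|\mathbf u'\|)\|\mathbf u-\mathbf u'\|.
\]
By Proposition \ref{linear} and the contraction principle, \eqref{fixed} has a unique small solution with $l(\chi)=0$. It has norm $O(\eps)$ and depends continuously on the scales. Applying $d_v$ to \eqref{eq} gives $d_v\Psi=0$. Together these equations form a quasilinear first order system whose symbol is close to that of $d+d^*$, hence injective. So $\chi$ is smooth.
\end{proof}

\section{Computation of the obstruction}\label{obs}

\subsection{Three expansions}
We must choose $(t_1,t_2)$ so that $\lambda\in\cH$ vanishes. Its two components are $\langle\lambda,\gamma\rangle$ and $\int_N\lambda\wedge\gamma$.

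\begin{pro}\label{expansions}
For small $\eps$ the following hold.
\begin{itemize}
\item[(i)] $\lambda=(t_2^3-t_1^3)\gamma+O(\eps t^3)$.
\item[(ii)] There is a number $\delta\ne0$, depending only on $X$, such that $\int_N\lambda\wedge\gamma$ has the sign of $\delta$ once $t$ is small enough in terms of $X$.
\item[(iii)] As $t\to0$, uniformly in the other parameters,
\[
\int_N\lambda\wedge\gamma=-7\tau\,(\cV_1t_1^4+\cV_2t_2^4)+o(t^4)+O(|v|t^3).
\]
\end{itemize}
\end{pro}

\begin{proof}
(i) Let $\gamma'\in\cH$ be fixed. On the neck $d_v=d$, so \eqref{fixed} gives
\begin{align*}
d(\chi\wedge\zeta_{\gamma'})&=(d+\tau\star_S)\chi\wedge\zeta_{\gamma'}\\
&=\big(K(\mu)-e_0+\tau\cN+\tau(\star_S-\star_0)\chi-\tau\lambda_0h\psi_0\big)\wedge\zeta_{\gamma'} .
\end{align*}
In the last term we may replace $\psi_0$ by $\psi_0-\psi_S$. All terms in the bracket other than $K(\mu)$ are then $O((t/\rho)^{2\kappa})$. The form $\zeta_{\gamma'}$ has size $\rho^{-3}$ and the slices have volume of order $\rho^6$. As $2\kappa>4$, these terms integrate to $O(t^4)$. Orient both boundary components like $N$. By \eqref{pair},
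\begin{equation}\label{periods}
\int_N\mu\wedge\gamma'=\int_{\partial C_2}\chi\wedge\gamma'-\int_{\partial C_1}\chi\wedge\gamma'+O(t^4).
\end{equation}
Here we used that $\zeta_{\gamma'}=\gamma'+O(t)$, as a form on $N$, along $\partial C_i$. Both boundary integrals are $O(\eps t^3)$, which proves (i).

(ii) Take $\gamma'=\gamma$ in \eqref{periods}. The left side is $\int_N\lambda\wedge\gamma$. On the right we may replace $\chi$ by $\varphi$, since $\int_{\partial C_i}\varphi_0\wedge\gamma=O(t^4)$.

Consider the domains of $E_X$ corresponding to the cores. Their cohomology is computed by $T$-invariant forms, and $H^3$ of either boundary is $\cH$. By Poincar\'e duality, the image of $H^3$ of either domain is a line in $\cH$. For the second domain this line is $\R\gamma$, because $d_v=d$ there and $\varphi_2$ is closed. The two lines are distinct, since otherwise the Mayer--Vietoris sequence would give $b_3(E_X)\ne0$.

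Let $\gamma'$ span the $i$-th line. Extend it to a $d_v$-closed $T$-invariant form on $C_i$, independent of the scales. In the fixed metric $g_i$ we have $d_v\varphi=\tau\Psi=O(t^4)$ on $C_i$. Stokes' theorem on $E_X$ gives
\begin{equation}\label{lagr}
\int_{\partial C_i}\varphi\wedge\gamma'=O_X(t^4),
\end{equation}
with a constant depending on $X$. In particular the integral over $\partial C_2$ in \eqref{periods} is $O_X(t^4)$.

Write the harmonic part of $\varphi|_{\partial C_1}$ as $t^3(x\gamma+y*\!\gamma)$. Then $x=1+O(\eps)$. By \eqref{lagr} the first line is not $\R*\!\gamma$. So it is spanned by $\gamma+\delta*\!\gamma$ with $\delta\ne0$, and $y=\delta x+O_X(t)$. The number $\delta$ is defined cohomologically, so it does not depend on $\tau$. Now \eqref{periods} gives
\[
\int_N\lambda\wedge\gamma=t^3\big(\delta x\|\gamma\|_{L^2}^2+O_X(t)\big),
\]
which proves (ii).

(iii) The form $\eta_i=\varphi_i-d\big(\beta\,(\frac13r^3\omega+\xi_i)\big)$ on $W_i$ is closed, and equals $c_i\gamma$ for $r\ge\frac32R$. Define a $3$-form $Z$ on $Y$ by $Z=\zeta$ on the neck and $Z=c_i\eta_i+\beta(\zeta-\gamma)$ on $C_i$. Then
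\[
|Z|=O(\rho^{-3}),\qquad|(d+\tau\star_0)Z|=O(t^3\rho^{-6}).
\]
Wedge \eqref{fixed} with $Z$ and integrate over $Y$. We obtain
\begin{align*}
\int_N\lambda\wedge\gamma={}&\int_Ye_0\wedge Z+\int_Y(d_v-d)\varphi\wedge Z+\int_Y\chi\wedge(d+\tau\star_0)Z\\
&+\tau\int_Y(\lambda_0h\psi_0-\cN)\wedge Z .
\end{align*}
The second integral is $O(|v|t^3)$. The last two are $O(\eps t^4)$, by the same count as in (i). It remains to evaluate the first.

On compact subsets of $W_1$,
\[
\varphi_0=t_1^3\big(\varphi_1+\tau t_1\dot\varphi_1+O(t^2)\big),\qquad\text{where}\quad \dot\varphi_i=\beta\left(-\tfrac14r^4\im\Omega+c_i\,r*\!\gamma\right).
\]
So $t_1^{-4}e_0\to\tau(d\dot\varphi_1-\psi_1)$ and $Z\to\eta_1$. On compact subsets of $W_2$ we have $\varphi_0=-t_2^3(\varphi_2-\tau t_2\dot\varphi_2+O(t^2))$. So $t_2^{-4}e_0\to\tau(d\dot\varphi_2-\psi_2)$ and $Z\to-\eta_2$, while the orientation of $Y$ is opposite to that of $\varphi_2$. By Lemma \ref{error} the rescaled integrands are bounded by $Cr^{-9}$, which is integrable. Dominated convergence gives
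\[
\int_Ye_0\wedge Z=\tau\,(I_1t_1^4+I_2t_2^4)+o(t^4),\qquad I_i=\int_{W_i}(d\dot\varphi_i-\psi_i)\wedge\eta_i .
\]
By Stokes' theorem, $I_i$ is the limit as $R'\to\infty$ of
\[
\int_{r=R'}\dot\varphi_i\wedge c_i\gamma+\int_{r=R'}\psi_i\wedge\left(\tfrac13r^3\omega+\xi_i\right)-7\Vol\big(W_i\setminus\{r>R'\}\big).
\]
By \eqref{asym} and \eqref{asympsi}, the two boundary integrals are combinations of $R'^7$, $R'^4$ and $R'$, up to $o(1)$. They have no constant term. Hence $I_i=-7\cV_i$.
\end{proof}

\subsection{Removing the remaining torsion}
If $\lambda=0$, then \eqref{eq} says that $d\varphi$ has no component of type $27$ on $E_X$. We show that $\varphi$ is then conformal to a nearly $\G_2$ structure. In this subsection all operators are those of $E_X$. We multiply integrals by $|p_3|/4$, so that by \eqref{int} they are comparable to integrals on $Y$. The symbol $o(1)$ refers to $\eps\to0$.

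\begin{lema}\label{gap}
There is $c_0>0$ such that, for small $\eps$, every invariant coclosed $1$-form $\theta$ on $(E_X,g_0)$ satisfies
\[
\|d\theta\|_{L^2}^2\ge(12+c_0)\|\theta\|_{L^2}^2,\qquad\|\rho^{-1}\theta\|_{L^2}\le C\|d\theta\|_{L^2}.
\]
\end{lema}

\begin{proof}
The radial Hardy inequality on the neck and the Poincar\'e inequality on the cores give $\|\rho^{-1}u\|_{L^2}\le C\|u\|_{H^1}$ for functions on $Y$. By Kato's inequality the same holds for invariant $1$-forms on $E_X$.

At the scale $\rho$, the metric $g_0$ on $E_X$ is locally close to a Ricci-flat metric where $\rho\le\sqrt t$. On $C_1$ this uses that the metric transverse to $X_0+v$ depends smoothly on $v$. Where $\rho\ge\sqrt t$ it is locally close to the sine cone. Thus $|\Ric-6g_0|=o(1)\rho^{-2}$. The Bochner formulas for a coclosed form now give
\begin{align*}
\|d\theta\|^2&=\|\nabla\theta\|^2+6\|\theta\|^2+o(1)\|\theta\|_{H^1}^2,\\
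\|d\theta\|^2&=\tfrac12\|\mathcal L_{\theta^\sharp}g_0\|^2+12\|\theta\|^2+o(1)\|\theta\|_{H^1}^2 .
\end{align*}
The first formula proves the second inequality.

Suppose that the first inequality fails for every $c_0$. Then there is a sequence with $\eps\to0$, $\|\theta\|=1$ and $\limsup\|d\theta\|^2\le12$. It is bounded in $H^1$, and $\mathcal L_{\theta^\sharp}g_0\to0$ in $L^2$. By the Hardy inequality no mass concentrates at the tips. So a subsequence converges to a non-zero invariant Killing field of the sine cone. We saw in section \ref{sine} that there is none.
\end{proof}

\begin{pro}\label{torsion}
If $\eps$ is small and $\lambda=0$, then $\tilde\varphi=(1-f-\lambda_0h)^3\varphi$ is a nearly $\G_2$ structure on $E_X$. Its metric has no unit Killing field.
\end{pro}

\begin{proof}
Let $\tilde\psi=\Theta(\tilde\varphi)$. By \eqref{eq},
\[
d\tilde\varphi=\tau\tilde\psi+3\theta\wedge\tilde\varphi
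\]
for an invariant $1$-form $\theta$. The metric $\tilde g$ is $(1+o(1))g_0$, and $\rho|d\tilde\psi|=o(1)$. We use $\tilde g$ for norms and types.

Differentiate the equation and take the component of type $7$. Using $\pi_7d\tilde\psi=4\theta\wedge\tilde\psi$ and \eqref{alg}, we get $\tau\,\theta\wedge\tilde\psi+6\star\pi_7d\theta=0$. Hence
\begin{equation}\label{curl}
d\theta\wedge\tilde\psi=-\tfrac\tau2\star\theta,\qquad|\pi_7d\theta|^2=\tfrac{\tau^2}{12}|\theta|^2 .
\end{equation}
By Stokes' theorem,
\[
2\|\pi_7d\theta\|^2-\|\pi_{14}d\theta\|^2=\int d\theta\wedge d\theta\wedge\tilde\varphi=\int\theta\wedge d\theta\wedge d\tilde\varphi=-\tfrac{\tau^2}2\|\theta\|^2 .
\]
It follows that $\|d\theta\|^2=\frac34\tau^2\|\theta\|^2=12\|\theta\|^2$.

Write $\theta=\theta_0+du$ with $\theta_0$ invariant and coclosed for $g_0$. By \eqref{curl}, Stokes' theorem and Lemma \ref{gap},
\[
2\,|\langle du,\theta\rangle|=\Big|\int du\wedge d\theta_0\wedge\tilde\psi\Big|=\Big|\int du\wedge\theta_0\wedge d\tilde\psi\Big|\le o(1)\|du\|\,\|\rho^{-1}\theta_0\|\le o(1)\|\theta\|^2 .
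\]
So $\|\theta\|\le(1+o(1))\|\theta_0\|$, and $\|d\theta_0\|^2\le(12+o(1))\|\theta_0\|^2$. Lemma \ref{gap} forces $\theta_0=0$, and then $\theta=0$.

A unit Killing field $\xi$ satisfies $|\nabla\xi|^2=\Ric(\xi,\xi)=6$. Suppose that such fields exist along a sequence with $\eps\to0$. Pull them back to a small ball in the smooth part of $C_2$, using the local isometries of section \ref{twist}. On this ball $t_2^{-2}\tilde g\to g_2$ in $C^1$. A subsequence of the fields $t_2\xi$ then converges to a parallel unit vector field. This is impossible, since $g_2$ is real analytic with holonomy $\G_2$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Since $0.95^4>\frac23$, Proposition \ref{volumes} gives $\cV_1t_1^4+\cV_2t_2^4\ge c't^4$ for a constant $c'>0$. Choose first $t_+>0$ small, and then $\mathcal U$ so small that $|v|$ is small compared with $t_+$. We can arrange three things.
\begin{itemize}
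\item All the preceding results hold for $0<t\le t_+$.
\item By Proposition \ref{expansions}(i), $\langle\lambda,\gamma\rangle$ is negative for $t_2/t_1=0.95$ and positive for $t_2/t_1=1.05$.
\item By Proposition \ref{expansions}(iii), $\int_N\lambda\wedge\gamma$ has the sign of $-\tau$ for $t=t_+$.
\end{itemize}

Now fix a free $X$ with $[X]\in\mathcal U$, and choose $\tau=4\sgn\delta$. By Proposition \ref{expansions}(ii) there is $t_-\in(0,t_+)$ such that $\int_N\lambda\wedge\gamma$ has the sign of $\tau$ for $t=t_-$. Apply the Poincar\'e--Miranda theorem to the rectangle
\[
t_-\le t\le t_+,\qquad0.95\le t_2/t_1\le1.05 .
\]
It gives parameters with $\lambda=0$. Proposition \ref{torsion} then provides a nearly $\G_2$ structure on $E_X$ with property (ii). It is invariant under the $3$-torus $T/S^1$. The volume of $Y$ is uniformly bounded and $|p_3|$ is comparable to $|X|$, so (iii) follows from \eqref{int}. \qed

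\section{The diffeomorphism type}\label{top}

\subsection{The Kreck--Stolz invariants}
Let $E$ be an oriented Eschenburg space. It bounds a spin manifold $V$ over which a generator of $H^2(E)$ extends to a class $\mathbf z$. Let $\mathbf p$ be the first Pontryagin class of $V$, and put
\[
S_1(V)=\frac{\mathbf p^2}{896}-\frac{\sign V}{224},\qquad S_2(V)=\frac{\mathbf z^4}{24}-\frac{\mathbf z^2\mathbf p}{48},\qquad S_3(V)=\frac{2\mathbf z^4}3-\frac{\mathbf z^2\mathbf p}{12}.
\]
The products are defined because $H^3(E;\Q)=H^4(E;\Q)=0$. The classes $s_j(E)\in\Q/\Z$ of these numbers do not depend on $V$, and they are killed by $2688\,|H^4(E)|$. By the theorem of Kreck and Stolz \cite{KS}, two Eschenburg spaces with the same $|H^4|$ and the same $s_1,s_2,s_3$ are diffeomorphic.

Let $X$ be free with $p_1p_2p_3\ne0$. As in Kruggel's computation \cite{Kr}, we use a coboundary with quotient singularities. The third and first columns identify $\SU(3)$ with the boundary of
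\[
\mathcal D=\{(x,y)\in\C^3\times\C^3:\ |x|=1,\ |y|\le1,\ x\perp y\}.
\]
The circle acts on $x$ with weights $p_i$ and on $y$ with weights $p_i-q_1$. The orbifold $V_X=\mathcal D/S^1$ bounds $E_X$, and it is smooth away from $y=0$. Let $\mathbb L$ be the line bundle associated with the circle, and $\mathbf z$ its Chern class. Then $V_X$ is the disc bundle over $S^5/S^1$ of a bundle with total Chern class
\[
\frac{\prod\big(1+(p_i-q_1)\mathbf z\big)}{1-q_1\mathbf z}=1+(q_2-q_1)\mathbf z+Q(X)\mathbf z^2 .
\]
The tangent bundle of $V_X$ is stably a combination of powers of $\mathbb L$, with determinant $\mathbb L^{2q_2}$. So $V_X$ is a spin orbifold.

Orient $V_X$ so that $\int_{S^5/S^1}\mathbf z^2=1/(p_1p_2p_3)$, with the complex orientation on the fibres. Then
\begin{equation}\label{sig}
\mathbf z^4=\frac1{Q(X)\,p_1p_2p_3},\qquad\sign V_X=\sgn\big(Q(X)\,p_1p_2p_3\big),
\end{equation}
and $\mathbf p$ is $\mathbf z^2$ times a polynomial in $X$.

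Glue $V_X$ to a smooth coboundary. Apply Kawasaki's theorems \cite{Kaw} to the signature operator $B$ and to the Dirac operators $D_n$ twisted by $\mathbb L^n$. The result is, modulo $\Z$,
\begin{equation}\label{KSorb}
\begin{split}
s_1(E_X)&\equiv S_1(V_X)+\epsilon(D_0)+\tfrac1{224}\,\epsilon(B),\\
s_{n+1}(E_X)&\equiv S_{n+1}(V_X)+\epsilon(D_n)-\epsilon(D_0)\qquad(n=1,2).
\end{split}
\end{equation}
Here $\epsilon$ is the sum, over $\xi\in S^1\setminus\{1\}$, of the integrals over $\mathcal D^\xi/S^1$ of the usual fixed point integrands.

Let $\{i,j,l\}=\{1,2,3\}$. The normal weights of the $i$-th coordinate circle in $S^5\subset\mathcal D$ are
\begin{equation}\label{weights}
w\in\{p_j,\ p_l,\ p_j-q_1,\ p_l-q_1\}.
\end{equation}
If $\xi$ fixes exactly this circle, its contributions to $\epsilon(B)$ and $\epsilon(D_n)$ are
\begin{equation}\label{local}
\frac1{p_i}\prod_w\frac{\xi^w+1}{\xi^w-1}\qquad\text{and}\qquad\frac1{p_i}\cdot\frac{\xi^{q_2+n}}{\prod_w(1-\xi^w)} .
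\end{equation}
The factor $1/p_i$ accounts for both the order of the isotropy group and the orientation.

\subsection{Periodicity along null lines}
We evaluate the sums \eqref{local} by residues, as is classical for higher Dedekind sums \cite{Z}.

\begin{pro}\label{periodic}
Let $X$ be free with $p_1p_2p_3\ne0$. Let $U\in\Lambda$ satisfy $Q(U)=0$ and be $Q$-orthogonal to $X$. Assume that the three ratios $\kappa_i=p_i(U)/p_i(X)$ are distinct. Then there is $k_0\ge1$ such that, for all $k\in k_0\Z$, the vector $X+kU$ is free and $E_{X+kU}$ is diffeomorphic to $E_X$.
\end{pro}

\begin{proof}
The value $Q=Q(X+kU)$ is constant. All weights are affine functions of $k$, and
\[
p_i(k)=p_i(0)\,m_i,\qquad m_i=1+\kappa_ik .
\]
If $\kappa_i\ne0$, let $k_i=-1/\kappa_i$ be the zero of $p_i(k)$. At $k=k_i$ we have $(p_j-q_1)(p_l-q_1)=Q$. So the product of the weights \eqref{weights} there is
\begin{equation}\label{product}
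\prod_ww(k_i)=Q\,p_j(k_i)\,p_l(k_i)\ne0 .
\end{equation}
Choose an integer $d>0$ with all $dk_i\in\Z$, and put $A_w=d\,w(k_i)\in\Z\setminus\{0\}$. Let $M>2$ be a multiple of $dQ\,p_1(0)p_2(0)p_3(0)\prod A_w$, the product being over all these $i$ and $w$. Choose $k_0$ divisible by $M$ such that every $m_i$ is an integer congruent to $1$ modulo $M$ for $k\in k_0\Z$. We consider only such $k$. By \eqref{free}, $X+kU$ is free.

We claim that each $s_j(E_{X+kU})$ is congruent modulo $\Z$ to a fixed rational function of $k$, for all these $k$ \emph{including} $k=0$. We go through the terms of \eqref{KSorb}.

\emph{Characteristic numbers.} These are rational in $k$, by \eqref{sig}. The signature is treated below.

\emph{Elements $\xi$ of order dividing $p_1(0)p_2(0)p_3(0)$.} Their action on $\mathcal D$ and on the bundles involved does not depend on $k$. Their integrands are polynomials in $\mathbf z$ with coefficients polynomial in $k$. The top power of $\mathbf z$ integrates over $\mathcal D^\xi/S^1$ to the reciprocal of a product of some of the $p_i(k)$. So these contributions are rational in $k$.

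\emph{The remaining elements.} Any other $\xi$ with a fixed point satisfies $\xi^{p_i(k)}=1$ for some $i$ with $\kappa_i\ne0$. Write $m=m_i$. As $m$ is prime to $M$, we can write uniquely
\[
\xi=\xi_1\eta^d,\qquad\xi_1^{p_i(0)}=1,\quad\eta^m=1,\quad\eta\ne1 .
\]
Since $d(k-k_i)=-dk_i\,m$ is divisible by $m$, we have $\xi^{w(k)}=\xi_1^{w(0)}\eta^{A_w}$. This is not $1$, so $\xi$ fixes only the $i$-th circle. The factor $\xi^{q_2+n}$ is rewritten in the same way. By \eqref{local}, these elements contribute
\[
\frac1{p_i(0)}\sum_{\xi_1}\ \frac1m\sum_{\eta^m=1,\ \eta\ne1}R_{\xi_1}(\eta).
\]
Here $R=R_{\xi_1}$ is a rational function independent of $k$. Its poles lie among $0$, $\infty$ and the $M$-th roots of unity.

Apply the residue theorem to
\[
R(\eta)\,\frac{\eta^m+1}{\eta^m-1}\,\frac{d\eta}{2\eta}.
\]
The residue at an $m$-th root of unity $\eta\ne1$ is $R(\eta)/m$. The residues at the $M$-th roots of unity are rational functions of $m$, because $m\equiv1$ modulo $M$. Let $R^0_n$ and $R^\infty_n$ be the coefficients of $\eta^n$ in the Laurent series of $R$ at $0$ and $\infty$. We find that $\frac1m\sum R(\eta)$ is a rational function of $k$ plus
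\begin{equation}\label{ends}
\sgn(m)\Big[\tfrac12(R^0_0+R^\infty_0)+\sum_{n\ge1}\big(R^0_{-n|m|}+R^\infty_{n|m|}\big)\Big].
\end{equation}

For the Dirac operators, the Laurent coefficients are integer combinations of powers of $\xi_1$. They become integers after applying $\frac1{p_i(0)}\sum_{\xi_1}$. So \eqref{ends} contributes an integer plus $\sgn(m)$ times a fixed element of $\frac12\Z$. This is constant modulo $\Z$.

For the signature operator, $R$ is regular at $0$ and $\infty$, with both values equal to $\prod_w\sgn A_w$. By \eqref{sig} and \eqref{product}, the difference $\sign V_{X+kU}-\epsilon(B)$ is therefore a rational function of $k$ plus
\[
\sgn\big(Q\,p_1(k)p_2(k)p_3(k)\big)-\sum_{i:\ \kappa_i\ne0}\sgn\big(Q\,p_i(k)\,p_j(k_i)\,p_l(k_i)\big).
\]
Regard this as a function of a real variable $k$. It is locally constant away from the distinct points $k_i$, and at each $k_i$ the two jumps cancel. So it is constant. This proves the claim.

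The rational functions of the claim take values in $(2688\,Q)^{-1}\Z$ on $k_0\Z$. A rational function with this property is a polynomial with rational coefficients. After replacing $k_0$ by a multiple, these polynomials are constant modulo $\Z$ on $k_0\Z$. The Kreck--Stolz theorem completes the proof.
\end{proof}

\subsection{Proofs of Theorem \ref{main3} and of Theorem \ref{main1}}
Write $E=E_X$. If the triples $p$ and $q$ had the same maximum and the same minimum, they would agree up to order, and $X$ would not be free. So some weight occurs in only one of the triples. Permuting the weights and exchanging the triples preserves the diffeomorphism type. We may therefore assume that $q_3=0$ and $p_1p_2p_3\ne0$.

The form $Q$ is split over $\Q$, since it vanishes on the plane $p=q$. For a free $X$, the null lines in $X^\perp$ form a smooth conic $\mathcal C_X\subset\R P^3$. It has a rational point, so its rational points are dense. For $i\ne j$, the non-zero functional
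\[
U\mapsto p_i(U)/p_i(X)-p_j(U)/p_j(X)
\]
vanishes on $X$. As $Q(X)\ne0$, it cannot also vanish on $X^\perp$. So all but finitely many rational points of $\mathcal C_X$ satisfy the hypotheses of Proposition \ref{periodic}. Letting $k\to\infty$ there, we obtain:
\begin{itemize}
\item[$(*)$] Every neighbourhood of a point of $\mathcal C_X$ contains $[X']$ for infinitely many free $X'$ with $p_1'p_2'p_3'\ne0$ and $E_{X'}\cong E_X$.
\end{itemize}

The null vector $X_0$ lies in exactly two isotropic planes $\Pi$ and $\Pi'$. Choose $0\ne U\in\Pi\cap X^\perp$, so that $[U]\in\mathcal C_X$. If $[U]=[X_0]$, then $(*)$ proves Theorem \ref{main3}.

Otherwise $U\notin\Pi'$, and $U^\perp$ meets $\Pi'$ transversally in the line $\R X_0$. By $(*)$ choose $X'$ with $E_{X'}\cong E$ and with $[X']$ so close to $[U]$ that the line $X'^\perp\cap\Pi'$ lies in the interior of $\mathcal U$. This line is a point of $\mathcal C_{X'}$. Applying $(*)$ to $X'$ proves Theorem \ref{main3}. \qed

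\medskip

Finally, let $\mathcal U$ be the neighbourhood of Theorem \ref{main2}. By Theorem \ref{main3}, a given Eschenburg space is diffeomorphic to $E_X$ for a sequence of free $X$ with $[X]\in\mathcal U$ and $|X|\to\infty$. Theorem \ref{main2} provides nearly $\G_2$ structures on it, invariant under $3$-tori, with volumes tending to zero. They have no unit Killing field, so they are proper and are not squashed $3$-Sasaki structures. This proves Theorem \ref{main1}. \qed

\end{document}
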